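\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\numberwithin{equation}{section}

\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Coh{Coh}
\DeclareMathOperator\Perf{Perf}
\DeclareMathOperator\Spa{Spa}
\DeclareMathOperator\Spf{Spf}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Fil{Fil}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\gr{gr}
\newcommand{\cind}{\text{\rm c-Ind}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\wa}{\mathrm{wa}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\iso}{\mathrm{iso}}
\newcommand{\pre}{\mathrm{pre}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ibb}{\mathbb{I}}
\newcommand{\Tbb}{\mathbb{T}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
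\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\Dfrak}{\mathfrak{D}}
\newcommand{\Xfrak}{\mathfrak{X}}
\newcommand{\Zfrak}{\mathfrak{Z}}
\newcommand{\efrak}{\mathfrak{e}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sV}{\mathsf{V}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{expl}[theo]{Example}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\begin{document}
\title[Coherent sheaves on Emerton--Gee stacks]{On coherent sheaves on Emerton--Gee stacks \\ and weakly admissible filtered $\varphi$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the generic fibre of the Emerton--Gee stack and the \'etale locus in the stack of $(\varphi,\Gamma)$-modules over the Robba ring have the same coherent sheaves and the same coherent cohomology. We deduce that coherent sheaves on a potentially semi-stable Emerton--Gee stack, up to isogeny, are the coherent sheaves on a stack of weakly admissible filtered modules, and we compute the cohomology of the structure sheaf up to bounded torsion. As an application we construct, for every group $\GL_d(K)$, a fully faithful functor from completed compact inductions of locally algebraic representations to coherent sheaves on the Emerton--Gee stack with $p$ inverted.
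\end{abstract}
\maketitle

\section{Introduction}

The theorem of Colmez and Fontaine \cite{CF} classifies the potentially semi-stable representations of the Galois group of a $p$-adic field $K$ by weakly admissible filtered $(\varphi,N)$-modules. This paper is about the form that this classification takes for moduli stacks, and about its consequences for the $p$-adic Langlands program.

Arithmetic families of filtered $\varphi$-modules were introduced by Pappas and Rapoport \cite{PR} and studied by Hellmann \cite{He1} and by Hartl and Hellmann \cite{HH}. They form an explicit quotient stack, in which weak admissibility is an open condition. In the crystalline case, the characteristic polynomial of Frobenius maps the weakly admissible locus onto an affinoid \cite{He2}. For regular weights, the functions on this affinoid form the Banach--Hecke algebra of Schneider and Teitelbaum \cite{ST}, \cite{BS}.

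On the integral side, Emerton and Gee \cite{EG} constructed a formal algebraic stack $\Xcal_d$ of \'etale $(\varphi,\Gamma)$-modules of rank $d$. Emerton, Gee and Hellmann \cite[\S6.1]{EGH} conjecture that the derived category of smooth $p$-power torsion representations of $\GL_d(K)$ embeds into a derived category of sheaves on $\Xcal_d$. The groups for which such an embedding has been constructed are $\GL_1$ and, by Dotto, Emerton and Gee, $\GL_2(\Q_p)$; see \cite[\S7]{EGH}. In general the conjecture relates functions on closed substacks of $\Xcal_d$ to Hecke algebras. Modulo $p$, this relation was confirmed for sufficiently generic components of the reduced stack in \cite{HJKLW} and \cite{Le}.

For locally analytic representations, \cite{EGH} uses a second stack $\Xfrak_d$, which parametrizes $(\varphi,\Gamma)$-modules over the Robba ring. Mikami \cite{Mi2} proved that it is an Artin stack, and its global functions were determined in \cite{LSW}, \cite{Mi2}. Porat \cite{Po} constructed a morphism $\pi_d$ from the generic fibre $\Xcal_{d,\eta}$ of $\Xcal_d$ to $\Xfrak_d$. We call its image the \emph{\'etale locus} $\Xfrak_d^{\et}$. The fibres of $\pi_d$ are spaces of lattices, and they vary in a complicated way with the reduction modulo $p$. Our first result says that coherent sheaves do not see these fibres.

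\begin{theo}\label{mainA}
For all $d$ and $K$, pullback along $\pi_d:\Xcal_{d,\eta}\to\Xfrak_d^{\et}$ is an equivalence on coherent sheaves, on perfect complexes and on pseudo-coherent complexes. In particular it preserves coherent cohomology. The same holds after an arbitrary base change on $\Xfrak_d^{\et}$.
\end{theo}

Now fix a Hodge type $\lambda$ and an inertial type $\tau$, both arbitrary. Let $\Xcal$ be one of the closed substacks $\Xcal^{\mathrm{crys},\lambda,\tau}$, $\Xcal^{\mathrm{ss},\lambda,\tau}$ of $\Xcal_d$ that parametrize potentially crystalline, respectively potentially semi-stable, objects of this type. Let $\Dfrak$ be the corresponding stack of filtered modules and $\Dfrak^{\wa}$ its weakly admissible locus.

\begin{theo}\label{mainB}
The period morphism $\Pi:\Xcal_\eta\to\Dfrak$ has image $\Dfrak^{\wa}$ and induces an equivalence
\[\Coh(\Xcal)[1/p]\simeq\Coh(\Dfrak^{\wa}).\]
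If $\mathcal F$ corresponds to $\mathcal G$, then $H^i(\Xcal,\mathcal F)[1/p]=H^i(\Dfrak^{\wa},\mathcal G)$ for all $i$.
\end{theo}

The stack $\Xcal$ has no explicit description in general, whereas $\Dfrak^{\wa}$ is given by linear algebra. This makes it possible to compute. Let $\Zcal_\tau$ be the variety of semisimple Weil representations of type $\tau$. Let $\Zcal_\tau^\lambda\subset\Zcal_\tau^{\an}$ be the affinoid on which the Newton polygon lies on or above the Hodge polygon of $\lambda$ and has the same end points.

\begin{theo}\label{mainC}
We have $H^0(\Xcal,\Ocal_\Xcal)[1/p]=\Ocal(\Zcal_\tau^\lambda)$. For $i>0$ the group $H^i(\Xcal,\Ocal_\Xcal)$ is killed by a power of $p$. In particular $\Xcal$ is connected.
\end{theo}

Finally we turn to $\sG=\GL_d(K)$. A regular Hodge type $\lambda$ determines an irreducible algebraic representation $\sV_\lambda$ of $\sG$. Let $\sK_n\subset\sK=\GL_d(\Ocal_K)$ be the principal congruence subgroup of level $n\geq1$. Let $\mathsf B_{n,\lambda}$ be the universal unitary completion of $\cind_{\sK_n}^{\sG}\sV_\lambda$. We write $\mathrm{Ban}_n$ for the category of Banach representations that are direct summands of finite sums of the $\mathsf B_{n,\lambda}$, with $\lambda$ varying. The completed compact induction of any finite-dimensional representation $\sigma\otimes\sV_\lambda$ of a compact open subgroup, with $\sigma$ smooth, lies in $\mathrm{Ban}_n$ for large $n$.

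\begin{theo}\label{mainD}
Let $d$, $K$ and $n$ be arbitrary, and let the coefficient field be large enough. There is a fully faithful functor
\[\mathfrak A:\mathrm{Ban}_n\longrightarrow\Coh(\Xcal_d)[1/p]\]
which is compatible with the action of the Bernstein centre. If $\sigma(\tau)$ and $\sigma^{\mathrm{crys}}(\tau)$ are the Schneider--Zink types of an inertial type of level $n$, then $\mathfrak A$ sends the completions of
\[\cind_{\sK}^{\sG}(\sigma(\tau)\otimes\sV_\lambda)\quad\text{and}\quad\cind_{\sK}^{\sG}(\sigma^{\mathrm{crys}}(\tau)\otimes\sV_\lambda)\]
to the structure sheaves of $\Xcal^{\mathrm{ss},\lambda,\tau}$ and $\Xcal^{\mathrm{crys},\lambda,\tau}$.
\end{theo}

Thus for regular $\lambda$ the ring in Theorem \ref{mainC} is a completed Hecke algebra. Theorem \ref{mainD} gives the full faithfulness predicted by \cite{EGH} for these representations, in degree zero and after inverting $p$. We prove nothing about higher extension groups of representations or about $p$-torsion representations. We also do not address twists of $\mathfrak A$ by line bundles, which do not affect the theorem but may be needed to match the normalization of \cite{EGH}.

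The stacks are related as follows, and the square is cartesian.
\[\xymatrix{
 & \Xcal_\eta\ar@{^{(}->}[r]\ar[d]_{\Pi} & \Xcal_{d,\eta}\ar[d]^{\pi_d}\\
\Zcal_\tau^\lambda & \Dfrak^{\wa}\ar[l]\ar@{^{(}->}[r] & \Xfrak_d^{\et}.
}\]

The main idea is a contraction. The sum of two lattices in a family of $(\varphi,\Gamma)$-modules is locally again a lattice. Hence $(\Lambda,t)\mapsto\Lambda+t\Lambda_0$ contracts a bounded set of lattices to a point. The parameter $t$ runs through an annulus modulo the unit circle, and coherent sheaves are insensitive to this ``interval''. The formalism is modelled on that of Morel and Voevodsky \cite{MV}. Quotients by affinoid tori were identified with tropicalizations by Ulirsch \cite{Ul}. Theorem \ref{mainC} then follows by applying the quantization theorem of Teleman \cite{Te} and Halpern-Leistner \cite{HL} to a stability condition that varies with the slopes of Frobenius. The sheaves in Theorem \ref{mainD} come from the family of Emerton and Helm \cite{EH}, as in Hellmann's treatment \cite{He3} of smooth representations. For the smooth categorical correspondence itself see \cite{BCHN}.

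Section 2 fixes notation. Sections 3 and 4 contain the contraction argument and the proof of Theorem \ref{mainA}. In section 5 we study the period morphism and prove Theorem \ref{mainB}, and in section 6 we prove Theorem \ref{mainC}. Section 7 describes the endomorphisms of $\mathsf B_{n,\lambda}$, and in section 8 we construct the functor $\mathfrak A$.

\section{Preliminaries}

Let $K$ be a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field of order $q$. The coefficient field $E$ is a finite extension of $\Q_p$ with ring of integers $\Ocal$. It is assumed large enough for the data under discussion, and we fix an embedding $K\subset E$. Valuations are written additively. Unless stated otherwise $v(\varpi)=1$, so that $v(q)=[K:\Q_p]$. Rigid spaces are viewed as adic spaces.

\subsection{Stacks and generic fibres}
A \emph{prestack} is a functor from affinoid $E$-algebras to groupoids. Stacks are taken for the \'etale topology. Let $\bF$ be an \'etale sheaf on affinoids with values in a complete $\infty$-category. For a prestack $\Ycal$ we put
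\[\bF(\Ycal)=\varprojlim_{\Spa A\to\Ycal}\bF(A).\]
This turns colimits into limits and is unchanged by stackification. The examples we need are finite modules $\Coh$, perfect complexes $\Perf$, and pseudo-coherent complexes $D^-_{\rm coh}$. They satisfy descent by \cite{BG}, \cite{Ma}.

An \emph{Artinian quotient} of an affinoid algebra $A$ is a quotient of finite dimension over $E$. A finite $A$-module is projective, or a map of finite $A$-modules is bijective, as soon as this holds over all Artinian quotients.

A \emph{model} of $A$ is an open $\Ocal$-subalgebra $R$ that is topologically of finite type. The models form a filtered system with union $A^\circ$. For a formal stack $\Xcal$ over $\Ocal$ we put $\Xcal^{\pre}(A)=\varinjlim_R\Xcal(R)$. The generic fibre $\Xcal_\eta$ is the stackification of $\Xcal^{\pre}$.

\begin{lem}\label{generic}
Let $\Xcal$ be a $p$-adic formal algebraic stack with affine diagonal, flat and of finite type over $\Ocal$. Then $\Coh(\Xcal)[1/p]\to\Coh(\Xcal_\eta)$ is an equivalence, and $H^i(\Xcal,\mathcal F)[1/p]=H^i(\Xcal_\eta,\mathcal F_\eta)$.
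\end{lem}
\begin{proof}
Let $\Spf R_\bullet$ be the \v Cech nerve of a smooth affine atlas. Then $\Spa R_\bullet[1/p]$ is the \v Cech nerve of a covering of $\Xcal_\eta$. Computing with these nerves gives full faithfulness and the statement on cohomology.

Let $P$ be a finite $R_0[1/p]$-module with a descent datum, written as a coaction $\rho:P\to R_1\otimes_{R_0}P$. Choose a finite $R_0$-submodule $P_0$ spanning $P$ and put $P_1=\rho^{-1}(R_1\otimes P_0)$. Then $p^mP_0\subset P_1\subset P_0$ for some $m$. By flatness, $R_1\otimes P_1$ is the kernel of the map $R_1\otimes P\to R_2\otimes(P/P_0)$ induced by $\rho$. The cocycle condition therefore gives $\rho(P_1)\subset R_1\otimes P_1$, and $P_1$ descends to $\Xcal$.
\end{proof}

\subsection{Families of $(\varphi,\Gamma)$-modules}
For a model $R$, let $\bA_R$ be the $p$-adic completion of $R(\!(T)\!)$. It is noetherian and $p$-torsion free. The $R$-linear Frobenius $\varphi(T)=(1+T)^p-1$ is finite and flat. Fontaine's ring $\bA_{K,R}$ for the extension $K(\mu_{p^\infty})/K$ is finite \'etale over $\bA_R$. The groupoid $\Xcal_d(R)$ consists of the projective \'etale $(\varphi,\Gamma)$-modules $\Lambda$ of rank $d$ over $\bA_{K,R}$. The ring $\bA_{K,R}[1/p]$ depends only on $A=R[1/p]$.

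An \emph{isogeny} is an isomorphism $\Lambda[1/p]\cong\Lambda'[1/p]$ of $(\varphi,\Gamma)$-modules. We write $\Xcal_d^{\iso}(A)$ for the groupoid with the same objects as $\Xcal_d^{\pre}(A)$ and with isogenies as morphisms.

The groupoid $\Xfrak_d(A)$ consists of the $(\varphi,\Gamma)$-modules of rank $d$ over the relative Robba ring $\mathcal R_{K,A}$. By the main theorem of \cite{Po}, base change from the overconvergent subring $\bA^\dagger_{K,R}$ to $\bA_{K,R}$ is an equivalence on projective \'etale $(\varphi,\Gamma)$-modules. This defines $\pi_d(\Lambda)=\Lambda^\dagger\otimes\mathcal R_{K,A}$. The next lemma is essentially contained in \cite[\S6]{KL}.

\begin{lem}\label{robba}
The map $\Hom(\Lambda,\Lambda')[1/p]\to\Hom(\pi_d\Lambda,\pi_d\Lambda')$ is bijective. Hence $\Xfrak_d^{\et}$ is the stackification of $\Xcal_d^{\iso}$.
\end{lem}
\begin{proof}
We take internal homomorphisms, restrict scalars to the ring for $\Q_p$, and embed the resulting projective module as a summand of a free one. It then suffices to show the following: if $y=P\varphi(y)$, with $y$ a vector over the Robba ring and $P$ a matrix over $\bA^\dagger_R$, then $y$ has bounded coefficients.

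Write $|\cdot|_\rho$ for the Gauss norm of radius $\rho$. There is a constant $c$ with $|P|_\rho\leq\rho^{-c}$ for all $\rho$ close to $1$. Hence $|y|_{\rho^{1/p}}\leq\rho^{-c/p}|y|_\rho$. Iterating, we find that $|y|_\rho$ stays bounded as $\rho\to1$.
\end{proof}

A Hodge type $\lambda$ consists of integers $\lambda_{\sigma,1}\leq\dots\leq\lambda_{\sigma,d}$ for each embedding $\sigma:K\to E$. They are the jumps of the filtration on $D_{\rm dR}$. The type is \emph{regular} if all the inequalities are strict. We put
\[h(k)=\sum_\sigma(\lambda_{\sigma,1}+\dots+\lambda_{\sigma,k}).\]

Let $\Xcal$ be $\Xcal^{\mathrm{crys},\lambda,\tau}$ or $\Xcal^{\mathrm{ss},\lambda,\tau}$. By \cite[\S3.2, Theorem 4.8.12]{EG} it is a closed substack of $\Xcal_d$ which satisfies the hypotheses of Lemma \ref{generic}. Its points over a finite flat $\Ocal$-algebra are the Galois representations which are potentially crystalline, respectively potentially semi-stable, of type $(\lambda,\tau)$ after inverting $p$.

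Since $A$ embeds in the product of its Artinian quotients $B$, a point $\Lambda\in\Xcal_d(R)$ lies in $\Xcal(R)$ if and only if all the associated Galois representations $V_B$ have this property. In particular $\Xcal^{\pre}$ is \emph{closed under isogeny}. We write $\Xcal^{\iso}$ for its image in $\Xcal_d^{\iso}$.

\section{Tropical intervals}

Let $\Tbb=\Spa E\langle t^{\pm1}\rangle$ be the unit circle, so that $\Tbb(A)=(A^\circ)^\times$. It acts freely on the annulus $C_n=\{|p|^n\leq|t|\leq1\}$.

\begin{defn}
The \emph{tropical interval} is the quotient sheaf $\Ibb_n=C_n/\Tbb$. Its end points are $t=1$ and $t=p^n$. A sheaf $\bF$ is \emph{tropically invariant} if $\bF(S)\to\bF(S\times\Ibb_n)$ is an equivalence for all affinoids $S$ and all $n$.
\end{defn}

\begin{prop}\label{invariant}
The sheaves $\Coh$, $\Perf$ and $D^-_{\rm coh}$ are tropically invariant.
\end{prop}
\begin{proof}
Let $S=\Spa A$. The $k$-th term of the \v Cech nerve of $S\times C_n\to S\times\Ibb_n$ is
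\[S\times\{(t_0,\dots,t_k)\in C_n^{k+1}\mid |t_0|=\dots=|t_k|\}.\]
Write $B^k$ for its algebra. The Laurent monomials form an orthogonal basis of $B^k$ over $A$, and the norm of a monomial depends only on its total degree. Taking the constant term with respect to $t_0$ is therefore continuous. It splits the augmented cosimplicial $A$-module $A\to B^\bullet$. Hence $P\to P\otimes_AB^\bullet$ is split for every module or complex $P$, and pullback is fully faithful in all three cases.

Next let $P$ be a $\Tbb$-equivariant finite $B^0$-module. Expanding the coaction writes every $y\in P$ as a convergent sum $\sum_iy_i$, where $y_i$ has weight $i$. The elements $t^{-i}y_i$ are invariant. So the invariants generate a dense submodule, and this is all of $P$ because submodules of finite modules are closed. We obtain an equivariant surjection $(B^0)^r\to P$. Applying the same argument to the kernel, we see that $P$ is the cokernel of a matrix with entries in $(B^0)^{\Tbb}=A$. This settles the case of $\Coh$.

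All face maps are flat. Hence both derived categories carry left complete standard $t$-structures, and pullback is $t$-exact. Essential surjectivity for $D^-_{\rm coh}$ follows from that for the hearts by passing to Postnikov towers. Finally, perfectness can be tested after the faithfully flat map $A\to B^0$.
\end{proof}

\begin{lem}\label{contract}
Let $\bF$ be tropically invariant and let $f:\Lcal\to S$ be a morphism of sheaves with a section $s$. Suppose there is a morphism $\Lcal\times\Ibb_n\to\Lcal$ which restricts to $s\circ f$ at one end point and to the identity at the other. Then $\bF(S)\to\bF(\Lcal)$ is an equivalence.
\end{lem}
\begin{proof}
Writing $\Lcal$ as a colimit of affinoids shows that $\bF(\Lcal)\to\bF(\Lcal\times\Ibb_n)$ is an equivalence. The two end points both induce an inverse of it. Hence $f^*s^*$ is homotopic to the identity, and $s^*f^*$ is the identity in any case.
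\end{proof}

\section{Lattices in families of $(\varphi,\Gamma)$-modules}

Let $\Lambda_0\in\Xcal_d^{\pre}(A)$. A \emph{lattice} in $\Lambda_0[1/p]$ is an object $\Lambda\in\Xcal_d^{\pre}(A)$ together with an isogeny to $\Lambda_0$, up to isomorphism. Equivalently, it is a finite projective submodule over $\bigcup_R\bA_{K,R}$ which spans $\Lambda_0[1/p]$ and is an \'etale $(\varphi,\Gamma)$-module. Lattices can be multiplied by units of $A$, and units of $A^\circ$ act trivially.

\begin{lem}\label{ideals}
Let $J\subset\bA_R$ be an ideal which contains a power of $p$ and satisfies $\varphi(J)\subset J$. Then $J=I\bA_R$ for an open ideal $I\subset R$.
\end{lem}
\begin{proof}
We may work in $\bar R(\!(T)\!)$, where $\bar R=R/p^m$. There $\varphi^n(T)$ tends to zero $T$-adically. If $f\in J\cap\bar R[\![T]\!]$, then $\varphi^n(f)$ tends to the constant term $f(0)$. Ideals of the noetherian ring $\bar R[\![T]\!]$ are closed, so $f(0)\in J$. We repeat this with $(f-f(0))/T$ and find that all coefficients of $f$ lie in $I=J\cap\bar R$. As $I$ is finitely generated, it generates $J$.
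\end{proof}

\begin{prop}\label{sum}
Let $\Lambda$ and $\Lambda'$ be lattices in $\Lambda_0[1/p]$. There is a finite affinoid covering of $\Spa A$ on whose members $\Lambda+\Lambda'$ is a lattice.
\end{prop}
\begin{proof}
Choose a model $R$ over which both lattices are defined, and regard $P=\Lambda+\Lambda'$ as a finite $\bA_R$-module. Then $P[1/p]$ is projective of some rank $r$. The map $\varphi^*P\to P$ is surjective, because it is so for both summands. It is injective, because $\varphi$ is flat. Fitting ideals commute with base change, so the $r$-th Fitting ideal $J$ of $P$ is stable under $\varphi$. It contains a power of $p$. By Lemma \ref{ideals} we have $J=I\bA_R$ for an open ideal $I$.

Let $\Spf R'$ be a chart of the admissible blow-up of $I$. The generic fibres of these charts cover $\Spa A$. Put $P'=P\otimes\bA_{R'}$. Its $r$-th Fitting ideal is generated by a divisor $f$ of a power of $p$. Locally on $\Spec\bA_{R'}$, one minor of a presentation matrix generates this ideal. Cramer's rule then shows that $P'$ modulo its $f$-torsion is generated by $r$ elements. (This is the flattening argument of Raynaud and Gruson.)

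It follows that the quotient $P''$ of $P'$ by its $p$-power torsion is locally generated by $r$ elements. A surjection from a free module of rank $r$ onto $P''$ is bijective after inverting $p$, hence bijective. So $P''$ is projective over $\bA_{R'}$, and therefore over the finite \'etale algebra $\bA_{K,R'}$. Now $P''$ is the sum of the base changes of $\Lambda$ and $\Lambda'$. It is \'etale, and $\Gamma$ acts continuously on it because it is a quotient of their direct sum.
\end{proof}

\begin{theo}\label{fibres}
Let $\Lambda_0\in\Xcal_d^{\pre}(A)$ and $S=\Spa A$. Let $\Lcal\to S$ be the sheaf of lattices in $\Lambda_0[1/p]$. Then $\bF(S)\to\bF(\Lcal)$ is an equivalence for every tropically invariant sheaf $\bF$.
\end{theo}
\begin{proof}
Consider the pairs of lattices whose sum is a lattice. This condition is stable under base change, and so is the formation of the sum. By Proposition \ref{sum}, every pair satisfies the condition locally. We therefore obtain a morphism of sheaves $+:\Lcal\times_S\Lcal\to\Lcal$.

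Let $\Lcal_n\subset\Lcal$ be defined by $p^n\Lambda_0\subset\Lambda\subset p^{-n}\Lambda_0$. Lattices are finitely generated, so $\Lcal$ is the increasing union of the $\Lcal_n$. The morphism
\[\Lcal_n\times\Ibb_{2n}\longrightarrow\Lcal_n,\qquad(\Lambda,t)\longmapsto\Lambda+t\,p^{-n}\Lambda_0\]
is the identity at $t=p^{2n}$ and is constant with value $p^{-n}\Lambda_0$ at $t=1$. Lemma \ref{contract} gives $\bF(\Lcal_n)=\bF(S)$. Hence $\bF(\Lcal)=\varprojlim\bF(\Lcal_n)=\bF(S)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}]
Let $\Ycal\to\Xfrak_d^{\et}$ be a morphism of stacks. Let $\Ycal'\subset\Ycal$ be the full subprestack of points whose image is of the form $\pi_d(\Lambda_0)$. Its stackification is $\Ycal$. By Lemma \ref{robba}, the fibre of $\pi_d$ over such a point $S\to\Ycal'$ is the sheaf $\Lcal$ of lattices in $\Lambda_0[1/p]$. For tropically invariant $\bF$ we get
\[\bF(\Ycal\times_{\Xfrak_d}\Xcal_{d,\eta})=\varprojlim_{S\to\Ycal'}\bF(\Lcal)=\varprojlim_{S\to\Ycal'}\bF(S)=\bF(\Ycal).\]
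Now apply Proposition \ref{invariant}.
\end{proof}

\section{The period morphism}

\subsection{Stacks of filtered modules}
Fix a finite Galois extension $L/K$ whose inertia group acts trivially on $\tau$. Let $L_0$ be its maximal absolutely unramified subfield. We write $\Dfrak(A)$ for the groupoid of filtered $(\varphi,N,\Gal(L/K))$-modules of type $(\lambda,\tau)$ with coefficients in $A$ and with projective graded pieces. In the potentially crystalline case we require $N=0$.

The proof of \cite[Proposition 4.1]{BS} works over any $E$-algebra. It identifies such a module with a Weil--Deligne representation on a projective $A$-module $V$, together with a filtration $\Fil_\sigma$ of $V$ for each $\sigma:K\to E$.

We put this in coordinates. Let $\Phi$ be a geometric Frobenius that corresponds to $\varpi$ under class field theory. Let $\tau_j$ run through representatives of the $\Phi$-orbits of irreducible constituents of $\tau$. Write $e_j$ for the dimension of $\tau_j$, $m_j$ for its multiplicity and $n_j$ for the length of its orbit. Put $d_j=n_je_j$ and $q_j=q^{n_j}$. Extend $\tau_j$ to a representation with finite image of the group generated by inertia and $\Phi^{n_j}$.

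The multiplicity space $U_j$ of $\tau_j$ in $V$ has rank $m_j$. It carries an automorphism $F_j$, induced by $\Phi^{n_j}$, and an endomorphism $N_j$. By Clifford theory these data determine the Weil--Deligne representation. We have $V=\bigoplus U_j^{d_j}$, and $\det(\Phi|V)$ is a root of unity times $\prod\det(F_j)^{e_j}$.

Let $G=\prod\GL_{m_j}$. Put $\efrak=\mathrm{Lie}\,G$ in the semi-stable case and $\efrak=0$ in the crystalline case. Let $\Fl$ be the variety of filtrations $(\Fil_\sigma)$ of type $\lambda$, and put
\[X_0=\{(F,N)\in G\times\efrak\mid F_jN_j=q_j^{-1}N_jF_j\},\qquad X=X_0\times\Fl.\]
Then $\Dfrak=[X^{\an}/G^{\an}]$. The scheme $X_0$ is a reduced complete intersection of dimension $\dim G$; see \cite[\S3]{HH}, \cite[\S2]{He3}.

Consider a point of $X$ over an algebraically closed valued field. A \emph{subobject} $U'$ is a family of subspaces $U'_j\subset U_j$ stable under $F_j$ and $N_j$. We put $V'=\bigoplus U_j'^{\,d_j}$ and
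\[\deg U'=\sum_\sigma\sum_ii\dim\gr^i_\sigma V',\qquad t_N(U')=\sum_je_j\,v(\det F_j|U'_j).\]
The point is \emph{weakly admissible} if $\deg U'\leq t_N(U')$ for all subobjects, with equality for $U$ itself. This defines $X^{\wa}\subset X^{\an}$ and $\Dfrak^{\wa}\subset\Dfrak$, as in \cite{He1}.

\subsection{Construction of the period morphism}
The next proposition is a form of the monodromy theorem in families, compare \cite{BC}, \cite[\S5.2]{EGH} and \cite{Mi1}. For tame $\tau$, a period morphism was also constructed by Wang \cite{Wa}. We give a proof of the version that we need.

We use the finiteness theorem of \cite[\S4.4]{KPX}: the cohomology of a $(\varphi,\Gamma)$-module $D$ over the Robba ring of $A$ is represented by a perfect complex in degrees $0,1,2$, compatibly with base change. As a consequence, there is a finite $A$-module $Q$ such that
\begin{equation}\label{corep}
(D\otimes_AY)^{\varphi=1,\Gamma}=\Hom_A(Q,Y)\quad\text{for all finite $A$-modules }Y.
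\end{equation}

\begin{prop}\label{period}
There is a fully faithful morphism of prestacks $\Pi:\Xcal^{\iso}\to\Dfrak$ which is given by Fontaine's functor over Artinian algebras.
\end{prop}
\begin{proof}
Let $\Lambda\in\Xcal^{\pre}(A)$, and let $D_L$ be the base change of $\pi_d(\Lambda)$ to the Robba ring of $L$. Choose $a\geq\max|\lambda_{\sigma,i}|$. Write $t=\log(1+T)$, and let $\ell$ be Berger's logarithm of $T$. Then
\[D^\sharp=\bigoplus_{0\leq i<d}t^{-a}D_L\cdot\ell^i\]
is a $(\varphi,\Gamma_L)$-module. It carries a monodromy operator and an action of $\Gal(L(\mu_{p^\infty})/K)$. We put $M=(D^\sharp)^{\Gamma_L}$.

Let $B$ be a local Artinian quotient of $A$ and $M_B=D_{\rm st}(V_B|_{G_L})$. By \cite[Theorem 3.6]{Be} and the exactness of $D_{\rm st}$, the $B$-module $M_B$ is free, and $(D^\sharp\otimes_AY)^{\Gamma_L}=M_B\otimes_BY$ for all finite $B$-modules $Y$. By weak admissibility, the eigenvalues of the $B$-linear operator $\varphi$ on $M_B$ have absolute value between $|p|^a$ and $|p|^{-a}$.

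Let $A'$ be the algebra of $\Spa A\times\{|p|^{a+1}\leq|u|\leq|p|^{-a-1}\}$. We apply \eqref{corep} to $D^\sharp\widehat\otimes_AA'$, with $\varphi$ replaced by $u^{-1}\varphi$, and obtain a finite $A'$-module $Q$. Testing against modules of finite length shows that $Q\otimes_AB$ is the $B$-dual of $M_B$, with $u$ acting as the transpose of $\varphi$. So the support of $Q$ does not meet the two boundary circles. It is therefore closed in $\Spa A\times\mathbb P^1$. Being proper and affinoid, it is finite over $A$. Hence $Q$ is a finite $A$-module, and it is projective because all $Q\otimes_AB$ are free.

The identity of $Q$ now gives a map $Q^\vee\to M$ which induces $Q^\vee\otimes_AB\cong M_B$ for all $B$. We claim that it is bijective. Let $y\in M$, and restrict to a closed annulus on which $y$ and $Q^\vee$ are defined. There $D^\sharp$ is a direct summand of an orthonormalizable Banach $A$-module. The map from $Q^\vee$ is injective on all classical fibres, so it is the inclusion of a direct summand. The component of $y$ in a complement vanishes over every $B$, so it is zero. This proves the claim. Thus $M$ is finite projective, and its formation commutes with base change.

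For large $n$, the localization map of \cite{Be} at the $p^n$-th roots of unity, composed with $\varphi^n$, sends $L\otimes_{L_0}M$ to $t^{-a}D^+_{\rm dif}$. For $i\geq-a$, let $\Fil^i$ be the kernel of the map to the finite projective $A$-module $t^{-a}D^+_{\rm dif}/t^iD^+_{\rm dif}$. Over $B$ this kernel is the $i$-th step of the Hodge filtration, which is a direct summand. So over $B$ the image is free, and a free submodule of a finite free $B$-module is a summand. Hence the cokernel is projective over every $B$, and therefore over $A$. It follows that $\Fil^i$ is a direct summand which commutes with base change. This defines $\Pi(\Lambda)=M$.

Finally, let $\Lambda'$ be a second object and $M'=\Pi(\Lambda')$. The functors
\[Y\mapsto\Hom(\pi_d\Lambda,\pi_d\Lambda'\otimes Y)\quad\text{and}\quad Y\mapsto\Hom(M,M'\otimes Y)\]
are both corepresented by finite $A$-modules. Applying the construction over $A\oplus Y$ gives a transformation from the first to the second. It is bijective for $Y$ of finite length, by the full faithfulness of Fontaine's functor. So it is an isomorphism, and we conclude by Lemma \ref{robba}.
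\end{proof}

\subsection{The image}
We also write $\Pi$ for the induced morphism $\Xcal_\eta\to\Dfrak$. We need to know that its image contains all weakly admissible points, and not only the classical ones. The analogous question for Breuil--Kisin modules was raised in \cite{He1}.

\begin{prop}\label{image}
The morphism $\Pi:\Xcal_\eta\to\Dfrak$ is smooth, and its image is $\Dfrak^{\wa}$.
\end{prop}
\begin{proof}
Let $S$ be the generic fibre of a smooth affine atlas of $\Xcal$. After passing to a finite affinoid covering of $S$, we have $S\times_\Dfrak X^{\an}=S\times G^{\an}$. We show that $S\times G^{\an}\to X^{\an}$ is smooth.

It suffices to lift points along a surjection $B\to\bar B$ of local Artinian $E$-algebras. Suppose $M\in\Dfrak(B)$ reduces to $\Pi(\bar\Lambda)$. Then $M$ is a successive extension of weakly admissible modules. By \cite{CF} it comes from a free $B$-linear Galois representation $V_B$. Lift a basis of the Galois lattice corresponding to $\bar\Lambda$ to a basis of $V_B$. In this basis the Galois group acts through $\GL_d(B^\circ)$, and by compactness through $\GL_d(R)$ for a model $R$. So $\bar\Lambda$ lifts. The smoothness of the atlas then provides the required point of $S$.

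The image $X'$ of $S\times G^{\an}\to X^{\an}$ is therefore open. Smooth surjections have sections \'etale locally, so $[X'/G^{\an}]$ is the image of $\Pi$. Let $W$ be the image of the product of $S$ with the affinoid group of integral points of $G$. Then $W$ is open and quasi-compact, and $X'=G^{\an}\cdot W$.

The set $W$ is a finite union of rational subsets of standard affinoids in affine charts of $X$. The functions defining a rational subset may be replaced by polynomials that approximate them. So $W$ is defined by a first-order formula in the language of valued fields. The same is true of weak admissibility. By \cite{CF}, the statement
\[\text{$x\in X(C)$ is weakly admissible}\iff\text{$gx\in W$ for some $g\in G(C)$}\]
holds for $C=\overline\Q_p$. The theory of algebraically closed non-trivially valued fields is model complete \cite{Ro}, so the statement holds for every algebraically closed valued extension $C$ of $\overline\Q_p$. We apply this to algebraic closures of the residue fields of points of $X^{\an}$ and of $(G\times X)^{\an}$. An element $g$ as above is defined over a finite extension of the residue field of $x$, so $(g,x)$ gives a point of $(G\times X)^{\an}$. We conclude that $X'=X^{\wa}$.
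\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
By Propositions \ref{period} and \ref{image}, the stackification of $\Xcal^{\iso}$ is $\Dfrak^{\wa}$. Since $\Xcal^{\pre}$ is closed under isogeny, the square in the introduction is cartesian. The theorem now follows from Theorem \ref{mainA} and Lemma \ref{generic}.
\end{proof}

\section{Cohomology of the weakly admissible locus}

\subsection{The Newton stratum}
Let $\Zcal=\Zcal_\tau=\Spec\Ocal(G)^G$, and write $x_{j,a}$ for the eigenvalues of $F_j$. For a set $J$ of indices $(j,a)$ put
\[d_J=\sum_{(j,a)\in J}d_j,\qquad y_J=\varpi^{-h(d_J)}\prod_{(j,a)\in J}x_{j,a}^{e_j}.\]
Write $y_{\rm tot}$ for $y_J$ when $J$ is the set of all indices. The \emph{Newton stratum} $\Zcal^\lambda$ is defined by the conditions $v(y_J)\geq0$ for all $J$ and $v(y_{\rm tot})=0$.

Let $\Zfrak_\tau^\circ$ be the ring of elements of $\Ocal(\Zcal)$ that are integral over the $\Ocal$-algebra generated by the $y_J$ and $y_{\rm tot}^{-1}$. It is of finite type over $\Ocal$, and $\Zfrak_\tau^\circ[1/p]=\Ocal(\Zcal)$. The generic fibre of its $p$-adic completion is $\Zcal^\lambda$, which is therefore affinoid. It is also connected, being the image of the domain in a torus defined by a non-empty convex polytope.

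The characteristic polynomials of the $F_j$ map $\Dfrak^{\wa}$ to $\Zcal^\lambda$. Indeed, $N_j$ lowers the valuation of eigenvalues. So for any given dimensions there is a subobject $U'$ carrying the eigenvalues of smallest valuation, and then $t_N(U')\geq\deg U'\geq h(\dim V')$.

We note that
\begin{equation}\label{invariants}
\Ocal(X_0)^G=\Ocal(\Zcal).
\end{equation}
To see this, recall that the invariants are generated by traces of words in $F_j^{\pm1}$ and $N_j$. Conjugation by $F_j$ multiplies a word of degree $k$ in $N_j$ by $q_j^{-k}$. So its trace vanishes if $k>0$.

\begin{theo}\label{acyclic}
The map $\Dfrak^{\wa}\to\Zcal^\lambda$ is surjective, and $R\Gamma(\Dfrak^{\wa},\Ocal)=\Ocal(\Zcal^\lambda)$.
\end{theo}

\subsection{Analytic quotients}
\begin{lem}\label{gaga}
Let $H$ be a product of general linear groups, and let $Y\to Q$ be a good quotient by $H$ of a reduced $E$-scheme of finite type. For every affinoid $S$ which is \'etale over $Q^{\an}$ we have $R\Gamma([Y_S^{\an}/H^{\an}],\Ocal)=\Ocal(S)$.
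\end{lem}
\begin{proof}
We first show that the invariant integral on $\Ocal(\GL_m)$ extends continuously to $\Ocal(\GL_m^{\an})$. Let $\Omega$ be Cayley's operator $\det(\partial/\partial g_{ij})$. For a homogeneous polynomial $f$, the integral of $f/\det^k$ vanishes unless $f$ has degree $mk$. In that case it equals $\Omega^k(f)/c_k$, where $c_k=\prod_{j<m}(k+j)!/j!$; see \cite[\S4.5]{DK}. The operator $\Omega$ preserves integrality, and $|c_k|^{-1}$ grows at most exponentially in $k$. So the integral converges on entire power series in the $g_{ij}$ and $\det^{-1}$, as required.

We may assume that $Q$ is affine. Then the spaces $Y_S^{\an}\times(H^{\an})^k$ are quasi-Stein, and their rings of functions form a complex that computes the cohomology. Integration over $H$ gives the usual contracting homotopy in positive degrees. The necessary identities hold on algebraic functions, and hence everywhere by density.

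In degree zero, integration is a continuous projector onto the invariants. It maps the dense subring $\Ocal(S)\otimes_{\Ocal(Q)}\Ocal(Y)$ onto $\Ocal(S)$. It remains to see that $\Ocal(S)$ is closed in $\Ocal(Y_S^{\an})$. As $Y\to Q$ is surjective, the finitely many Shilov points of $S$ lift to an affinoid in $Y_S^{\an}$. The supremum norm of this affinoid restricts to that of $S$, which is complete because $S$ is reduced.
\end{proof}

\subsection{Proof of Theorem \ref{acyclic}}
We show that $R\Gamma(\Dfrak^{\wa}_S,\Ocal)=\Ocal(S)$ for affinoids $S$ \'etale over $\Zcal^\lambda$. This assertion is \'etale local on $S$.

\emph{Step 1: separating the slopes.} Decompose each $U_j$ into blocks $U_b$, and let $H=\prod\GL(U_b)\subset G$. We write $d_b=d_j$ and $e_b=e_j$ if $U_b\subset U_j$. Let $H^\circ\subset H$ be the affine open subset on which different blocks of the same $U_j$ have coprime characteristic polynomials. Put $\Zcal_H=\Spec\Ocal(H^\circ)^H$. Then $\Zcal_H\to\Zcal$ is \'etale, and the pullback of $[X/G]$ is $[X_H/H]$. Here
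\[X_H\subset Y=H^\circ\times\efrak\times\Fl\]
is cut out by the equations $F_jN_j=q_j^{-1}N_jF_j$. It is a reduced complete intersection of codimension $\dim\efrak$. By \eqref{invariants} we have $R\Gamma(X_H,\Ocal)^H=\Ocal(\Zcal_H)$.

The locus in $\Zcal_H^{\an}$ on which the eigenvalues within each block have equal valuation is open. As the decomposition varies, these loci cover $\Zcal^{\an}$, as one sees by grouping the eigenvalues at a point according to their valuation. So we may assume that $S$ is \'etale over one of them. For $s\in S$, let $\theta_b(s)$ be $e_b$ times the common valuation in the block $b$.

Every $F$-stable subspace is a sum of subspaces $U'_b\subset U_b$. For a tuple $\theta=(\theta_b)$ put $\theta(U')=\sum\theta_b\dim U'_b$. We call a point of $Y$ \emph{$\theta$-semistable} if $\deg U'\leq\theta(U')$ for all subobjects, with equality for $U$. A point over $s$ is weakly admissible if and only if it is $\theta(s)$-semistable.

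Let $\Delta$ be the polytope of real tuples $\theta$ that satisfy $\sum k_b\theta_b\geq h(\sum k_bd_b)$ for all integers $0\leq k_b\leq\dim U_b$, with equality for the maximal choice. Semistability depends only on the signs of finitely many affine forms in $\theta$ with integer coefficients. Together with the forms defining $\Delta$, they divide $\Delta$ into relatively open rational cells $c$.

We write $Y_c$ for the semistable locus attached to $c$, and $X_c=X_H\cap Y_c$. If $c'\subset\bar c$, then $Y_c\subset Y_{c'}$. Each $\theta(s)$ has the signs of exactly one cell. This is true even if $s$ has higher rank, because a system of rational linear inequalities that is solvable in an ordered $\Q$-vector space containing $\Q$ is solvable in $\Q$.

\emph{Step 2: a fixed cell.} We claim that
\begin{equation}\label{quant}
R\Gamma(X_c,\Ocal)^H=\Ocal(\Zcal_H).
\end{equation}
Choose a rational $\theta\in c$. The smooth variety $Y$ is projective over $H^\circ\times\efrak$. We take the product of the Pl\"ucker line bundles of all steps of all the filtrations, and twist its linearization by a rational character of $H$.

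A cocharacter $\mu$ of $H$ gives a grading $U=\bigoplus U[a]$, and we put $U_{\geq a}=\bigoplus_{a'\geq a}U[a']$. The limit of $\mu(t)(F,N)$ for $t\to0$ exists if and only if all $U_{\geq a}$ are subobjects. For a suitable twist, the Hilbert--Mumford weight is then
\begin{equation}\label{HM}
\sum_a\bigl(\theta(U_{\geq a})-\deg U_{\geq a}\bigr).
\end{equation}
So $Y_c$ is the semistable locus in the sense of geometric invariant theory.

The complement of $Y_c$ has a Kempf--Ness stratification. Each stratum comes with a cocharacter $\mu$ and a set $Z$ of $\mu$-fixed points at which \eqref{HM} is negative. Let $\eta$ be the $\mu$-weight of the determinant of the conormal bundle of the stratum along $Z$. We use the quantization theorem \cite[\S2]{Te}, \cite[Theorem 3.29]{HL} in the following form. If $\mathcal E$ is an equivariant vector bundle whose $\mu$-weights along $Z$ have absolute value less than $\eta$, for every stratum, then $R\Gamma(Y,\mathcal E)^H=R\Gamma(Y_c,\mathcal E)^H$.

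For a representation of $\mathbb G_m$, let $w(-)$ denote minus the sum of its negative weights. The normal space of the stratum at $z\in Z$ is the negative part of $T_zY$ modulo the negative part of $\mathrm{Lie}\,H$. As $T_zY=\mathrm{Lie}\,H\oplus\efrak\oplus T_z\Fl$, we get
\[\eta=w(\efrak)+w(T_z\Fl).\]

The crucial point is that $w(T_z\Fl)>0$. The filtrations at $z$ are compatible with the grading. So $T_z\Fl$ is the sum of the spaces $\Hom(\gr_\sigma^iV[a],\gr_\sigma^{i'}V[a'])$ with $i>i'$, and such a space has weight $a'-a$. Suppose no negative weight occurs. Then for every $\sigma$ and $a$, the space $V_{\geq a}$ carries the smallest jumps of $\Fil_\sigma$. Since $\theta\in\Delta$, it follows that
\[\deg U_{\geq a}=h(\dim V_{\geq a})\leq\theta(U_{\geq a}).\]
So \eqref{HM} is non-negative, which is a contradiction.

The Koszul complex resolves $\Ocal_{X_H}$ by the bundles $\bigwedge^k\efrak^\vee\otimes\Ocal_Y$. Since $\efrak$ is self-dual, their weights have absolute value at most $w(\efrak)<\eta$. Hence $R\Gamma(X_c,\Ocal)^H=R\Gamma(X_H,\Ocal)^H$, which proves \eqref{quant}.

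The good quotient $Q_c$ of $X_c$ is projective over $\Zcal_H$. By \eqref{quant} the derived direct image of $\Ocal_{Q_c}$ is $\Ocal_{\Zcal_H}$. In particular $X_c\to\Zcal_H$ is surjective, which gives the first assertion of the theorem. Lemma \ref{gaga} and relative GAGA for $Q_c\to\Zcal_H$ now give
\begin{equation}\label{cell}
R\Gamma([X^{\an}_{c,S'}/H^{\an}],\Ocal)=R\Gamma(S',\Ocal)\quad\text{for all open }S'\subset S.
\end{equation}

\emph{Step 3: gluing.} Let $\Sigma\subset\Delta$ be a union of closed cells. The set $S_\Sigma$ of points $s$ whose cell lies in $\Sigma$ is open, since a closed cell is defined by non-strict inequalities between absolute values of units. Let $W_\Sigma$ be the weakly admissible locus in $X^{\an}_{H,S_\Sigma}$. We show by induction on the number of cells that
\[R\Gamma([W_\Sigma/H^{\an}],\Ocal)=R\Gamma(S_\Sigma,\Ocal).\]
Let $c$ be a cell of maximal dimension in $\Sigma$, and put $\Sigma'=\Sigma\setminus c$. Then $S_\Sigma=S_{\Sigma'}\cup S_{\bar c}$, with intersection $S_{\partial c}$. By Step 1 we also have an open covering
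\[W_\Sigma=W_{\Sigma'}\cup X^{\an}_{c,S_{\bar c}},\qquad\text{with intersection }X^{\an}_{c,S_{\partial c}}.\]
The claim follows by comparing the two Mayer--Vietoris sequences, using \eqref{cell} and the induction hypothesis. The case $\Sigma=\Delta$ is what we had to prove.\qed

\begin{proof}[Proof of Theorem \ref{mainC}]
By Theorems \ref{mainB} and \ref{acyclic} we have $R\Gamma(\Xcal,\Ocal)[1/p]=\Ocal(\Zcal^\lambda)$. The cohomology of $\Xcal$ is computed by a complex of $p$-adically complete flat $\Ocal$-modules. This complex becomes exact in positive degrees after inverting $p$, so the open mapping theorem bounds the torsion. Connectedness follows from that of $\Zcal^\lambda$.
\end{proof}

\section{Completed Hecke algebras}

From now on $\lambda$ is regular. Let $\sV_\lambda$ be the irreducible algebraic representation of $\mathrm{Res}_{K/\Q_p}\GL_d$ with highest weight $(i-1-\lambda_{\sigma,i})_{\sigma,i}$. We give it a $\sK$-invariant norm for which the weight spaces are orthogonal. Let $\Hcal_n$ be the Hecke algebra of $(\sG,\sK_n)$ over $E$, with its basis $T_g$ of double cosets. We use the following facts.

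\begin{itemize}
\item[(H1)] The smooth representations generated by their $\sK_n$-invariants form a finite product of Bernstein blocks. They are equivalent to $\Hcal_n$-modules, and Jacquet functors preserve the level \cite{BD}. We attach to an irreducible $\pi$ the Weil representation that corresponds to $\pi\otimes|\det|^{(1-d)/2}$ under local Langlands. This indexes the blocks by inertial types $\tau$, and it identifies the centre of $\Hcal_n$ with $\Zfrak=\prod_\tau\Ocal(\Zcal_\tau)$.
\item[(H2)] The block $\tau$ is equivalent to the category of modules over $\Hcal_\tau$, the tensor product of the affine Hecke algebras of $\GL_{m_j}$ with parameters $q_j$ \cite{BK}. The Bernstein generators of $\Hcal_\tau$ can be normalized to be the $x_{j,a}$. In particular $\Hcal_n$ is a finite projective $\Zfrak$-module.
\item[(H3)] Let $t_i=\mathrm{diag}(\varpi,\dots,\varpi,1,\dots,1)$, with $i$ entries $\varpi$. The non-zero eigenvalues of $T_{t_i}$ on $\pi^{\sK_n}$ are the eigenvalues of $q^{i(d-i)/2}t_i$ on the normalized Jacquet module of $\pi$ for $\GL_i\times\GL_{d-i}$ \cite[\S4]{Ca}.
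\end{itemize}

Put $\widetilde T_i=\varpi^{-h(i)}q^{i(i-1)/2}T_{t_i}$. By (H3), each non-zero eigenvalue of $\widetilde T_i$ is a root of unity times some $y_J$ with $d_J=i$. Here $J$ is the part of the cuspidal support that lies in $\GL_i$ in a constituent of the Jacquet module.

We put $\Zfrak^\circ=\prod_\tau\Zfrak_\tau^\circ$ and $\widehat\Zfrak=\prod_\tau\Ocal(\Zcal_\tau^\lambda)$. The next lemma is close to Hu's comparison \cite{Hu} of Emerton's condition with weak admissibility. We need it for all irreducible representations and all valuations.

\begin{lem}\label{emerton}
Let $\pi$ be an irreducible representation of level $n$ over an algebraically closed extension $C$ of $E$. Let $v$ be any valuation of $C$ which is non-negative on $\Ocal$ and on the eigenvalues of $\widetilde T_1,\dots,\widetilde T_d,\widetilde T_d^{-1}$. Then $v$ is non-negative on the image of $\Zfrak^\circ$.
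\end{lem}
\begin{proof}
We do not normalize $v$, and $v(p)$ may be zero. Put $\kappa=v(q)$ and $\tilde h=v(\varpi)h$. The slope of a constituent of the Weil representation is the valuation of the determinant of $\Phi$ on it, divided by its dimension. Twisting by $|\det|$ lowers slopes by $\kappa$.

By \cite[Theorem 6.1]{Ze}, $\pi$ embeds in a product of representations attached to segments, taken in any order in which no segment precedes a later one. We may choose this order such that the average slopes satisfy $s_1\leq\dots\leq s_r$. Let $l_b$ be the total dimension of the $b$-th segment. Frobenius reciprocity and the hypothesis give
\[l_1s_1+\dots+l_bs_b\geq\tilde h(l_1+\dots+l_b),\]
with equality for $b=r$. Since $\tilde h$ is convex, the polygon with slopes $s_b$ lies above $\tilde h$ everywhere. Hence $v(y_J)\geq0$ whenever $J$ is a union of whole segments.

Now let $J$ be arbitrary, and let it take dimension $k_b$ from the $b$-th segment. Then
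\[v(y_J)\geq\sum_b\Bigl(k_bs_b-\tfrac{\kappa}{2}k_b(l_b-k_b)\Bigr)-\tilde h\Bigl(\sum_bk_b\Bigr).\]
Since $\lambda$ is regular, $\tilde h(k)-\kappa k^2/2$ is convex. So the right hand side is concave in each $k_b$ separately. Its minimum is therefore attained when every $k_b$ is $0$ or $l_b$, and there it is non-negative.
\end{proof}

For the spherical and Iwahori--Hecke algebras the next theorem goes back to \cite{ST}, \cite{BS}. Completions without an algebraic factor were studied by Dat \cite{Da}.

\begin{theo}\label{hecke}
We have $\End_{\sG}(\mathsf B_{n,\lambda})=\Hcal_n^{\rm op}\otimes_\Zfrak\widehat\Zfrak$. If $\lambda\neq\lambda'$, then $\Hom_{\sG}(\mathsf B_{n,\lambda},\mathsf B_{n,\lambda'})=0$.
\end{theo}
\begin{proof}
The space in question is $\Hom_{\sK_n}(\sV_\lambda,\mathsf B_{n,\lambda'})$. It is a completed direct sum over the double cosets of $\sK_n$. The $\sV_\lambda$ remain irreducible and pairwise non-isomorphic on every open subgroup. So a double coset contributes zero if $\lambda\neq\lambda'$, and the line spanned by $T_g$ if $\lambda=\lambda'$. Hence the endomorphism ring is opposite to the completion of $\Hcal_n$ for the norm
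\[\Bigl\|\sum a_gT_g\Bigr\|=\max|a_g|\,\|g^{-1}\|_{\sV_\lambda}.\]
Let $\Hcal^\circ$ be the unit ball, which is a subring.

The $\widetilde T_i$ have norm $1$. Both $g\mapsto T_g$ and the norm are multiplicative on the monoid generated by $t_1,\dots,t_d,t_d^{-1}$, and $\sK$ normalizes $\sK_n$. By the Cartan decomposition, $\Hcal^\circ$ is therefore spanned over $\Ocal$ by the elements
\[T_k\,\widetilde T_1^{a_1}\cdots\widetilde T_d^{a_d}\,T_{k'},\qquad k,k'\in\sK,\quad a_1,\dots,a_{d-1}\geq0,\quad a_d\in\mathbb Z.\]
The description of the eigenvalues shows that the characteristic polynomials of the $\widetilde T_i$ and of $\widetilde T_d^{-1}$ on the $\Zfrak$-module $\Hcal_n$ have coefficients in $\Zfrak^\circ$. Hence $\Hcal^1=\Zfrak^\circ\Hcal^\circ$ is a finite $\Zfrak^\circ$-module. The completion of $\Hcal_n$ with respect to $\Hcal^1$ is $\Hcal_n\otimes_\Zfrak\widehat\Zfrak$.

Call a subset \emph{bounded} if it lies in $p^{-m}\Hcal^\circ$ for some $m$. It remains to show that $\Hcal^1$ is bounded. Suppose it is not. By noetherian induction we may pass to a quotient $\Hcal$ of $\Hcal_n$ in which the image of $\Hcal^1$ is unbounded, but becomes bounded modulo every non-zero two-sided ideal. We keep the same notation for the images.

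The set $I$ of all $y\in\Hcal$ for which $\Zfrak^\circ y$ is bounded is a two-sided ideal. The $\Zfrak^\circ$-module $I\cap\Hcal^1$ is finite, and hence bounded. If $I\neq0$, then $\Hcal^1\subset p^{-m}\Hcal^\circ+I$ for some $m$. This gives $\Hcal^1\subset p^{-m}(\Hcal^\circ+(I\cap\Hcal^1))$, which is bounded. So it suffices to find a non-zero element of $I$.

If $\Hcal$ is not prime, choose non-zero ideals with $I_1I_2=0$. Since $\Zfrak^\circ$ is bounded modulo $I_2$, we have $I_1\subset I$.

Suppose now that $\Hcal$ is prime. Then it embeds in a central simple algebra of some dimension $r$ over a field $k$, which it spans. We use a trick of Razmyslov. The Capelli polynomial
\[f(u;z)=\sum_{\gamma\in S_r}\mathrm{sgn}(\gamma)\,z_0u_{\gamma(1)}z_1\cdots u_{\gamma(r)}z_r\]
does not vanish identically on this algebra. Being multilinear, it does not vanish identically on $\Hcal^\circ$. Let $P\subset\Hcal^\circ$ be the $\Ocal$-span of its values on $\Hcal^\circ$.

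For $y\in\Hcal^\circ$ write $L_y$ for left multiplication by $y$. As $f$ is alternating in the $r$ variables $u_i$, we have
\[f((1+\xi y)u_1,\dots,(1+\xi y)u_r;z)=\det\nolimits_k(1+\xi L_y)\,f(u;z)\]
with $\xi$ an indeterminate. So $P$ is stable under the $\Ocal$-algebra $\mathcal T\subset k$ generated by the coefficients of the characteristic polynomials of all $L_y$.

A valuation of $\bar k$ which is non-negative on $\mathcal T$ is non-negative on the eigenvalues of all $y\in\Hcal^\circ$. By Lemma \ref{emerton} it is then non-negative on $\Zfrak^\circ$. Hence $\Zfrak^\circ$ is integral over $\mathcal T$. Being finitely generated, it is contained in $\sum\mathcal Tb_i$ for finitely many $b_i\in\Zfrak^\circ$. Then $\Zfrak^\circ P\subset\sum b_iP$ is bounded, and so $0\neq P\subset I$.
\end{proof}

\section{Banach representations and coherent sheaves}

In this section $\Dfrak$ is the potentially semi-stable stack of type $(\lambda,\tau)$, and $\Dfrak_0\subset\Dfrak$ is the locus $N=0$. We abbreviate $\Hcal=\Hcal_\tau$, $\Zfrak=\Ocal(\Zcal_\tau)$ and $\widehat\Zfrak=\Ocal(\Zcal_\tau^\lambda)$. Let $W=\prod S_{m_j}$.

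\subsection{The Emerton--Helm family}
The irreducible components $X_\mu$ of $X_0$ are indexed by the Jordan type $\mu$ of the generic $N$. Let $\Zcal_\mu\subset\Zcal$ be the closure of the image of $X_\mu$. On a dense open subset $\Zcal_\mu^\circ$, the eigenvalues of $F_j$ are distinct and form strings $x,q_jx,q_j^2x,\dots$ whose lengths are the parts of $\mu$, and no further pair has ratio $q_j$.

Over a point of $\Zcal_\mu^\circ$ the operator $F$ is regular semisimple, and $N$ ranges over a vector space. So the fibre of $X_0$ there is smooth and irreducible, and it is contained in $X_\mu$.

Let $\epsilon$ and $\epsilon'$ be the idempotents of the sign character and of the trivial character of the finite Hecke algebra in $\Hcal$. The right module $\Mcal=\epsilon\Hcal$ is free of rank one over $E[x_{j,a}^{\pm1}]$, and hence free of rank $|W|$ over $\Zfrak$. We have $\epsilon\Hcal\epsilon=\Zfrak\epsilon$, so every fibre of $\Mcal$ has a unique simple quotient. It corresponds to the generic representation with the given cuspidal support.

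Let $\Mcal_\mu$ be the image of $\Mcal$ in this quotient at the generic point of $\Zcal_\mu$. We shrink $\Zcal_\mu^\circ$ so that $\Mcal_\mu$ is locally free on it. For the component $N=0$ we have $\Mcal_\mu=\Mcal$. Following \cite{EH} and \cite{He3}, we define
\[\Scal=\mathrm{im}\Bigl(\Mcal\otimes_\Zfrak\Ocal_{X_0}\longrightarrow\bigoplus_\mu\Mcal_\mu\otimes k(X_\mu)\Bigr).\]
This is a $G$-equivariant coherent sheaf with a right action of $\Hcal$. Let $\Scal_\mu$ be its image in the summand $\mu$. The kernel of $\Scal\to\Scal_\mu$ is the subsheaf killed by the ideal of the union of the other components. We use the same letters for the pullbacks of these sheaves to $\Dfrak^{\wa}$.

\begin{lem}\label{order}
The algebra $\Hcal$ acts faithfully on $\Mcal$. Its image consists of the $\Zfrak$-linear endomorphisms which preserve the kernel of $\Mcal\to\Mcal_\mu$ for every $\mu$.
\end{lem}
\begin{proof}
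A fibre of $\Mcal$ has the composition factors of a principal series. By \cite[Theorem 4.2]{Ze} it is absolutely simple if and only if no two eigenvalues of any $F_j$ have ratio $q_j$. At such a point $\Hcal$ surjects onto $\End_\Zfrak(\Mcal)$. Both are free of rank $|W|^2$, so the action is faithful. Since $\Zfrak$ is normal, it remains to check the second assertion at the generic point of a divisor $x_{j,a}=q_jx_{j,b}$. This divisor is one of the $\Zcal_\mu$.

Let $R$ be the strict henselization at this point, and let $k$ be its residue field. The eigenvalues are distinct in $k$. So $\Mcal_R$ is a direct sum of lines indexed by the orderings of the eigenvalues, and $\Hcal_R$ contains the projectors onto these lines.

Let $s$ be a simple reflection, interchanging two variables $x$ and $x'$. The intertwining element of $s$ \cite[\S5]{Lu} permutes the lines according to $s$. After clearing denominators, its square is $(x-q_jx')(x'-q_jx)$ up to a unit. On a given line this is a uniformizer if $s$ swaps the two linked eigenvalues, and a unit otherwise.

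Divide the orderings into two classes, according to which of the two linked eigenvalues comes first. Any two orderings in one class are connected by steps of the second kind, and the two classes are connected by a step of the first kind. Hence $\Hcal_R$ contains all endomorphisms of $\Mcal_R$ which preserve the subspace of $\Mcal_k$ spanned by a certain one of the two classes. As $\Mcal_k$ is not simple, this subspace is its unique maximal submodule, that is, the kernel of $\Mcal_k\to\Mcal_\mu\otimes k$.
\end{proof}

\begin{prop}\label{endo}
We have $H^0(\Dfrak^{\wa},\Scal)=\Mcal\otimes_\Zfrak\widehat\Zfrak$ and $\End_{\Dfrak^{\wa}}(\Scal)=\Hcal^{\rm op}\otimes_\Zfrak\widehat\Zfrak$.
\end{prop}
\begin{proof}
Write $\widehat\Mcal=\Mcal\otimes_\Zfrak\widehat\Zfrak$. The restriction of $\Scal$ to $\Dfrak_0$ is $\Mcal\otimes_\Zfrak\Ocal$. By the crystalline case of Theorem \ref{acyclic}, the composite
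\[\widehat\Mcal\longrightarrow H^0(\Dfrak^{\wa},\Scal)\longrightarrow H^0(\Dfrak_0^{\wa},\Mcal\otimes_\Zfrak\Ocal)=\widehat\Mcal\]
is the identity. Let $s$ lie in the kernel of the second map, and let $s_\mu$ be its image in $\Scal_\mu$.

Let $z$ be a classical point of $\Zcal_\mu^\circ\cap\Zcal^\lambda$. On the fibre of $\Dfrak^{\wa}$ over $z$, the section $s_\mu$ is a function with values in the vector space $\Mcal_\mu\otimes k(z)$. By the proof of Theorem \ref{acyclic}, this fibre is the analytic quotient stack of an irreducible smooth variety with a projective good quotient. So the function is constant, by Lemma \ref{gaga}. The fibre meets $\Dfrak_0^{\wa}$ by Theorem \ref{acyclic}, so the constant is zero.

Thus $s_\mu$ vanishes over $\Zcal_\mu^\circ$. Since $\Scal_\mu$ is torsion free on $X_\mu$, it vanishes everywhere. Hence $s=0$, which proves the first assertion.

An endomorphism $f$ of $\Scal$ therefore induces a $\widehat\Zfrak$-linear endomorphism $g$ of $\widehat\Mcal$. It is determined by $g$, because $\Mcal$ generates $\Scal$. Moreover $f$ preserves the kernel of $\Scal\to\Scal_\mu$. The map $\Mcal_\mu\otimes_\Zfrak\widehat\Zfrak\to H^0(\Dfrak^{\wa},\Scal_\mu)$ is injective, because $\Mcal_\mu$ is torsion free and the fibres of $\Dfrak^{\wa}$ considered above are non-empty. So $g$ preserves the kernel of $\widehat\Mcal\to\Mcal_\mu\otimes_\Zfrak\widehat\Zfrak$ for every $\mu$. The description in Lemma \ref{order} commutes with the flat base change $\Zfrak\to\widehat\Zfrak$. Hence $g$ comes from a unique element of $\Hcal\otimes_\Zfrak\widehat\Zfrak$.
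\end{proof}

\subsection{Construction of the functor}
\begin{proof}[Proof of Theorem \ref{mainD}]
By Theorem \ref{mainB}, the sheaf $\Scal$ on $\Dfrak^{\wa}$ defines an object of $\Coh(\Xcal^{\mathrm{ss},\lambda,\tau})[1/p]$. We push it forward to $\Xcal_d$ and call the result $\Scal_{\lambda,\tau}$. Pushforward along a closed immersion is fully faithful. There are no non-zero morphisms between the objects attached to different pairs $(\lambda,\tau)$. Indeed, the intersection of the two closed substacks has empty generic fibre, and so it is killed by a power of $p$.

Let $P_\tau$ be the finite projective $\Hcal_\tau$-module which corresponds to the $\tau$-component of $\cind_{\sK_n}^{\sG}E$. We put
\[\mathfrak A(\mathsf B_{n,\lambda})=\bigoplus_\tau\Scal_{\lambda,\tau}\otimes_{\Hcal_\tau}P_\tau.\]
By Proposition \ref{endo}, the endomorphism ring of this object is
\[\prod_\tau\End_{\Hcal_\tau}(P_\tau)\otimes_{\Ocal(\Zcal_\tau)}\Ocal(\Zcal_\tau^\lambda).\]
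By Theorem \ref{hecke} this is $\End_{\sG}(\mathsf B_{n,\lambda})$. On both sides there are no non-zero morphisms between different $\lambda$. This defines a fully faithful functor on the $\mathsf B_{n,\lambda}$. It extends to direct summands of finite sums, since $\Coh(\Xcal_d)[1/p]$ is abelian. By construction, the Bernstein centre acts through the maps to the varieties $\Zcal_\tau$.

The compact inductions of $\sigma(\tau)$ and $\sigma^{\mathrm{crys}}(\tau)$ correspond to $\Hcal\epsilon$ and $\Hcal\epsilon'$, by the construction of these types in \cite[\S6]{SZ}. So we have to identify $\Scal\epsilon$ and $\Scal\epsilon'$. Both $\Mcal\epsilon$ and $\Mcal\epsilon'$ are free of rank one over $\Zfrak$. We have $\Mcal_\mu\epsilon\neq0$ for all $\mu$, whereas $\Mcal_\mu\epsilon'\neq0$ only for the component $N=0$. As $X_0$ is reduced, it follows that $\Scal\epsilon$ is the structure sheaf of $X_0$, and that $\Scal\epsilon'$ is the structure sheaf of the locus $N=0$.
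\end{proof}

The vanishing in Theorem \ref{mainC} does not come from a general finiteness property of these stacks, as the following example shows.

\begin{expl}
Let $K=\Q_p$ and $d=2$. Let $\tau$ be trivial, let $\lambda=(0,k)$ with $k\geq1$, and take the crystalline stack. With $a=\mathrm{tr}\,F$ and $b=p^{-k}\det F$ we have
\[H^0(\Xcal,\Ocal)[1/p]=E\langle a,b^{\pm1}\rangle.\]
The line bundle $\mathcal N=\mathcal{H}om(V/\Fil^k,\Fil^k)$ is the ideal sheaf of the divisor on which $\Fil^k$ is stable under $F$. A point of this divisor is weakly admissible if and only if $F$ acts on $\Fil^k$ with valuation $k$ and on the quotient with valuation $0$. So inside $\Dfrak^{\wa}$ the divisor is the classifying stack of a torus over the locus $|a|=1$. Theorems \ref{mainB} and \ref{acyclic} now show that every integral model of $\mathcal N$ on $\Xcal$ has
\[H^1[1/p]=E\langle a^{\pm1},b^{\pm1}\rangle/E\langle a,b^{\pm1}\rangle.\]
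This module is not finitely generated over the completed Hecke algebra.
\end{expl}

\end{document}
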